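\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,booktabs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{D_{\rm KL}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\title[Spiked Covariance and Spiked Wigner Matrices]{\bf Equivalence between Spiked Covariance and Spiked Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $n\times d$ matrix with independent $N(0,I+\theta uu')$ rows, and let $Y=\lambda uu'+W$, where $W$ is a $d\times d$ matrix from the Gaussian orthogonal ensemble. We ask when each of $X$ and $Y$ can be turned into the other, with small total variation error, by a polynomial-time map that does not know the unit vector $u$. The sample covariance matrix does this only if $d^3/n\to0$. We prove that, for small $\theta$, both maps exist with $\lambda$ of order $\theta\sqrt n$ as soon as $d=O(n)$, and with $\lambda\sim\theta\sqrt n$ if $d/n\to0$. No assumption is made on $u$. The constant and the range of $d$ are both optimal, even for maps with unlimited running time. We also prove that $n$ samples from $N(0,\Sigma)$, for an arbitrary well-conditioned $\Sigma$, are equivalent to one observation of $\Sigma+W/\sqrt n$, up to a constant factor in $n$ if $n\geq d^{1+\delta}$, and up to a power of $\log n$ if $n\geq Cd$. In particular, the two standard models of sparse principal component analysis are computationally equivalent throughout the range $n\geq d$.
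\end{abstract}

\maketitle

\section{Introduction}

Let $\cC_n(\Sigma)$ be the law of an $n\times d$ matrix whose rows are independent with distribution $N(0,\Sigma)$. Let $W$ be a $d\times d$ symmetric matrix whose entries on and above the diagonal are independent, with law $N(0,2)$ on the diagonal and $N(0,1)$ elsewhere. For a symmetric matrix $M$ and $N>0$, let $\cW_N(M)$ be the law of $M+W/\sqrt N$. If $u\in\R^d$ is a unit vector, then $\cC_n(I+\theta uu')$ is the spiked covariance model of Johnstone \cite{Jo}, and $\cW_1(\lambda uu')$ is the spiked Wigner model. This paper is about converting an observation from one model into an observation from the other.

The two models have been studied side by side for many years, and the answers agree under the substitution $\lambda=\theta\sqrt n$. For instance, the top eigenvalue leaves the bulk at $\theta=\sqrt{d/n}$ in one model and at $\lambda=\sqrt d$ in the other. For sparse $u$, the best known running times also agree \cite{DKWB}. Lower bounds based on the planted clique conjecture have been proved separately for the covariance model \cite{BR,GMZ,BB19} and for models with additive noise \cite{MW,BBH}. The Wigner model is usually easier to handle, because its entries are independent.

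The obvious link is the sample covariance matrix. For $X\sim\cC_n(I)$, however, $\sqrt n(X'X/n-I)$ approaches $W$ in total variation only if $d^3/n\to0$; see Jiang and Li \cite{JL} and Bubeck {\it et al}.\ \cite{BDER}. Brennan and Bresler \cite{BB19} use this approximation to pass from additive noise to Gaussian samples, and inherit the cubic condition. The closest work to ours is that of Bresler and Harbuzova \cite{BH}, who go below $d^3$ in the other direction. By a perturbation analysis of the Gram--Schmidt algorithm, among other tools, they map the sparse covariance model to the sparse Wigner model on parts of the parameter range with $n\geq d$. To our knowledge, two questions have remained open.

(1) Are the two spiked models computationally equivalent, in both directions and for all sparsity levels, whenever $n\geq d$?

(2) Does such an equivalence extend from spikes to general covariance matrices, and how large can $d$ be?

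We answer (1) affirmatively, with the optimal constant when $d/n\to0$. For (2), we show that the equivalence holds for all well-conditioned covariance matrices, with at most a polylogarithmic loss, and that $d$ of order $n$ is the exact limit. Table \ref{tab} summarizes the results for spikes.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
direction & $d=o(n)$ & $n=O(d)$\\
\midrule
covariance to Wigner (largest $\lambda$) & $\sim\theta\sqrt n$ & order $\theta n/\sqrt d$\\
Wigner to covariance (smallest $\lambda$) & $\sim\theta\sqrt n$ & order $\theta\sqrt d$
\end{tabular}
\medskip
\caption{\small\it Critical values of $\lambda$ under the assumptions of Theorem \ref{T3}.}
\label{tab}
\end{table}

We now fix the terminology. Write $\TV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$, and let $\KL$ be the Kullback--Leibler distance. The Pinsker inequality reads
\begin{equation}\label{pinsker}
\TV(\mu,\nu)\leq\sqrt{\KL(\mu\|\nu)/2}.
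\end{equation}
Let $(\mu_a)$ and $(\nu_a)$ be two families of laws with the same unknown parameter $a$. A {\it reduction from $\mu_a$ to $\nu_a$ with error $\eps$} is a randomized map $\Phi$, not depending on $a$, such that $\sup_a\TV(\Phi\mu_a,\nu_a)\leq\eps$. It may depend on the known quantities $n,d,\theta,\lambda,\eps$, and numbers determined by these are regarded as given. A reduction is {\it efficient} if it uses a number of real arithmetic operations, spectral decompositions and $N(0,1)$ draws that is polynomial in $n$, $d$ and $1/\eps$.

\begin{thm}\label{T1}
Let $n,d\geq1$, $0<\eps\leq1/2$, $0<|\theta|\leq1/2$, $\lambda\in\R$ and $r=6\sqrt{\log(nd/\eps)}$. Let the unknown parameter $P$ range over all orthogonal projections of $\R^d$, including $P=0$.
\begin{itemize}
\item[(i)] If $\sqrt n>\sqrt d+r$ and
$$|\lambda|\leq(1-|\theta|)^2\,(\sqrt n-\sqrt d-r)\,|\theta|,$$
there is an efficient reduction from $\cC_n(I+\theta P)$ to $\cW_1(\lambda P)$ with error $\eps$.
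\item[(ii)] If
$$|\lambda|\geq(1-|\theta|)^{-1}(\sqrt n+\sqrt d+r)\,|\theta|,$$
there is an efficient reduction from $\cW_1(\lambda P)$ to $\cC_n(I+\theta P)$ with error $\eps$.
\end{itemize}
\end{thm}

Both maps keep $P$ unchanged and send noise to noise. So every test or estimator for one model gives one for the other, under any prior or structural constraint on $P$, with failure probability larger by at most $\eps$.

The next result concerns general covariance matrices. Here $A\preceq B$ means that $B-A$ is positive semidefinite.

\begin{thm}\label{T2}
There are universal constants $c,C>0$ with the following property. Let $0<\eps\leq1/2$ and $d_*=d+\log(n/\eps)$. Suppose $n\geq Cd_*$, and set
$$\Lambda=\frac{\log(n/\eps)}{\log(n/d_*)}.$$
\begin{itemize}
\item[(i)] For $N=cn/\Lambda^4$, there is an efficient reduction from $\cC_n(\Sigma)$ to $\cW_N(\Sigma)$ with error $\eps$, over all positive definite $\Sigma\preceq I$.
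\item[(ii)] For $N=Cn\Lambda^2$, there is an efficient reduction from $\cW_N(\Sigma)$ to $\cC_n(\Sigma)$ with error $\eps$, over all $\Sigma\succeq I$.
\end{itemize}
\end{thm}

After rescaling, both parts apply to any class of matrices with eigenvalues in a fixed compact subinterval of $(0,\infty)$. If $\eps$ is a fixed negative power of $n$, then $\Lambda=O(\log n)$, and $\Lambda=O(1)$ when $n\geq d^{1+\delta}$ for a fixed $\delta>0$.

Our last theorem treats all values of $n$ and $d$, and shows that the rates cannot be improved.

\begin{thm}\label{T3}
Let $d\geq2$, $\theta>0$ and $\lambda>0$ depend on $n$, with $\theta\to0$, $\theta\sqrt n\to\infty$ and $\lambda\to\infty$. Write ${\rm Cov}\to{\rm Wig}$ if there are reductions from $\cC_n(I+\theta uu')$ to $\cW_1(\lambda uu')$, over all unit vectors $u$, with error tending to zero. Define ${\rm Wig}\to{\rm Cov}$ in the same way.
\begin{itemize}
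\item[(i)] If $\lambda\leq\theta n/(8\sqrt{n+d})$, then ${\rm Cov}\to{\rm Wig}$. Conversely, ${\rm Cov}\to{\rm Wig}$ implies $\lambda=O(\theta n/\sqrt{n+d})$.
\item[(ii)] If $\lambda\geq2\theta\sqrt{n+d}$, then ${\rm Wig}\to{\rm Cov}$. Conversely, ${\rm Wig}\to{\rm Cov}$ implies $\theta\sqrt{n+d}=O(\lambda)$.
\item[(iii)] Suppose $d/n\to0$ and $\lambda/(\theta\sqrt n)\to\sigma$. If $\sigma<1$, then ${\rm Cov}\to{\rm Wig}$ holds and ${\rm Wig}\to{\rm Cov}$ fails. If $\sigma>1$, the opposite is true.
\end{itemize}
The reductions asserted here take time polynomial in $n+d$ and also send noise to noise. The converse statements hold for all reductions, efficient or not.
\end{thm}

Thus the two spiked models are equivalent up to a constant factor in the signal if and only if $d=O(n)$.

\medskip
\noindent\textbf{Remarks and future questions}

{\bf A}. Our method has features in common with the comparison of Haar orthogonal and Gaussian matrices by Jiang and Ma \cite{JM}. They bound total variation through the Kullback--Leibler distance, in which the linear part of a log-determinant cancels. They also study the Gram--Schmidt coupling one column at a time, each new column being a Gaussian vector seen through a matrix determined by the past. Our argument has analogues of both steps, with the following differences.
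\begin{enumerate}
\item The data are revealed in $L$ steps along a Brownian bridge, in place of column by column, and each increment is regressed on the current position.
\item The residual of each regression has an unknown covariance matrix, but it is within $O(1/L)$ of the identity after scaling. By the cancellation above, ignoring the difference costs $O(nd/L^2)$ per step. Since $L$ is ours to choose, the total cost $O(nd/L)$ places no restriction on $d$.
\item Known random matrices that multiply the noise are removed by adding more noise. This needs only a bound on extreme singular values, which is why $n\geq d$ replaces $n\geq d^3$.
\end{enumerate}

{\bf B}. Several tools are borrowed. Our bridge is the F\"ollmer process \cite{Fo} of a Gaussian law. The splitting of one Gaussian observation into independent copies is the cloning of \cite{BBH}, and products of cloned samples appear in \cite{BH}. Completing a known covariance matrix to a multiple of the identity is used in \cite{Pe,BB20}. Random rotation of the samples, as in Lemma \ref{dilute}, is used in \cite{BBH,BB19}.

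{\bf C}. By Theorem \ref{T1}(ii), computational lower bounds for the sparse Wigner model, such as those in \cite{BBH}, carry over to the covariance model for every $n\geq d$, with $\theta$ of order $\lambda/\sqrt n$. Composing (i) and (ii) shows that, for $d=o(n)$ and $\theta\to0$, positive and negative spikes are equivalent up to a factor $1+o(1)$ in $\theta$. It also shows that $n$ and $\theta$ then matter only through $|\theta|\sqrt n$.

{\bf D}. We do not know whether the powers of $\Lambda$ in Theorem \ref{T2} can be removed when $n$ is of order $d$. The converse statements in Theorem \ref{T3} concern reductions that work on the whole sphere. They do not exclude reductions designed for sparse vectors when $n=o(d)$.

\medskip
The remaining sections are arranged as follows.

\noindent\textbf{Section \ref{S2}: Proof of Theorem \ref{T1}}, including the two basic constructions.

\noindent\textbf{Section \ref{S3}: Proof of Theorem \ref{T2}}.

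\noindent\textbf{Section \ref{S4}: Proof of Theorem \ref{T3}}.

\noindent\textbf{Section \ref{S5}: Appendix}, with the proofs of three lemmas.

\section{Proof of Theorem \ref{T1}}\label{S2}

\subsection{Preliminary Results}\mbox{}

\noindent\textbf{Notation}. (a) A {\it standard matrix} has independent $N(0,1)$ entries. The letters $G$ and $Z$, with or without decorations, denote standard matrices. Newly introduced ones are independent of everything before them.

(b) $A'$ is the transpose of $A$, $\|A\|$ is its operator norm, and $\|A\|_\HS$ is its Hilbert--Schmidt norm.

(c) In Sections \ref{S2} and \ref{S3},
$$L=\lceil256nd/\eps^2\rceil,\qquad h=1/L,\qquad t_\ell=\ell h,\qquad r=6\sqrt{\log(nd/\eps)}.$$
Since $L\leq257nd/\eps^2$ and $\eps\leq1/2$, we have
\begin{equation}\label{Lr}
\sqrt{ndh}\leq\eps/16\qquad\mbox{and}\qquad Le^{-r^2/2}\leq\eps/8.
\end{equation}

We begin with two distance formulas. Since $W$ has density proportional to $\exp(-\|W\|_\HS^2/4)$,
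\begin{equation}\label{klW}
\KL\big(\cW_N(M_1)\,\|\,\cW_N(M_2)\big)=\frac N4\|M_1-M_2\|_\HS^2.
\end{equation}
Let $x_1,\dots,x_d$ be the eigenvalues of $\Sigma_2^{-1/2}\Sigma_1\Sigma_2^{-1/2}-I$. If they are all at least $-1/2$, then
\begin{equation}\label{klC}
\KL\big(\cC_n(\Sigma_1)\,\|\,\cC_n(\Sigma_2)\big)=\frac n2\sum_{i=1}^d\big[x_i-\log(1+x_i)\big]\leq\frac n2\sum_{i=1}^dx_i^2.
\end{equation}

The next lemma is Theorem II.13 of Davidson and Szarek \cite{DS}.

\begin{lem}\label{sv}
Let $G$ be an $m\times d$ standard matrix and $s>0$. The event $\|G\|>\sqrt m+\sqrt d+s$ has probability at most $e^{-s^2/2}$. If $m\geq d$, the same bound holds for the event that the smallest singular value of $G$ is less than $\sqrt m-\sqrt d-s$.
\end{lem}

Since $W$ has the law of $(G+G')/\sqrt2$, it follows that $\|W\|\leq\sqrt2(2\sqrt d+s)$ with probability at least $1-e^{-s^2/2}$.

\begin{lem}\label{tools}
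(a) Let $A$ be measurable with respect to a $\sigma$-algebra $\mathcal F$, with $\|A\|\leq\sigma$, and let $G,\tilde G$ be independent of each other and of $\mathcal F$. Then $AG+(\sigma^2I-AA')^{1/2}\tilde G$ is $\sigma$ times a standard matrix independent of $\mathcal F$.

(b) Let $N_1,\dots,N_m>0$ with $\sum N_i\leq N$. From an observation of $\cW_N(M)$ one can generate $M+\sqrt{2/N_i}\,G_i$, $1\leq i\leq m$, with independent $G_i$'s, without knowing $M$.

(c) If $|\lambda_2|\leq|\lambda_1|$ and $\lambda_1\neq0$, one can turn $\cW_1(\lambda_1P)$ into $\cW_1(\lambda_2P)$ without knowing $P$.
\end{lem}

\noindent\textbf{Proof}. (a) Given $\mathcal F$, the columns are independent centered normal vectors with covariance matrix $\sigma^2I$.

(b) By adding noise we may assume $\sum N_i=N$. Add an independent copy of $(G-G')/\sqrt{2N}$ to the observation. The result $Y$ has the law of $M+\sqrt{2/N}\,G$. Put $H_i=\sqrt{2/N_i}\,\tilde G_i$ and $\bar H=\sum N_iH_i/N$. Corresponding entries of $Y+H_i-\bar H$ and $Y+H_j-\bar H$ have covariance $2\delta_{ij}/N_i$, so these matrices have the required joint law.

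(c) With $\alpha=\lambda_2/\lambda_1$, multiply by $\alpha$ and add an independent copy of $\sqrt{1-\alpha^2}\,W$. \done

Now let $\Delta$ be symmetric with $\|\Delta\|\leq1/2$, and define
$$M_t=\Delta(I+t\Delta)^{-1},\qquad 0\leq t\leq1.$$
Then $\|M_t\|\leq1$, and $\|M_t-M_s\|\leq|t-s|$ because $\frac{d}{dt}M_t=-M_t^2$. Given $X\sim\cC_m(I+\Delta)$, generate an independent random walk $B_\ell=\sqrt h(\tilde G_1+\dots+\tilde G_\ell)$ of $m\times d$ matrices, and set
\begin{equation}\label{bridge}
V_\ell=t_\ell X+B_\ell-t_\ell B_L,\qquad 1\leq\ell\leq L.
\end{equation}
This requires no knowledge of $\Delta$. The following lemma is proved in the Appendix.

\begin{lem}\label{markov}
We have $V_\ell\sim\cC_m(t_\ell(I+t_\ell\Delta))$. Moreover, for $1\leq\ell<L$,
\begin{equation}\label{step}
V_{\ell+1}-V_\ell=hV_\ell M_{t_\ell}+\sqrt h\,G_\ell\,(I+hM_{t_\ell})^{1/2},
\end{equation}
where $G_\ell$ is a standard matrix independent of $V_1,\dots,V_\ell$.
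\end{lem}

Our first construction turns samples into a matrix with white noise.

\begin{prop}\label{forward}
Let $0<\eta\leq1/2$ and $m\leq n$ with $\sqrt m>\sqrt d+r$. Let $w\neq0$ be a real polynomial with $w(0)=0$. Set
$$K=\int_0^1\frac{w(t)^2}{t}\,dt,\qquad f_w(x)=\int_0^1\frac{x\,w(t)}{1+tx}\,dt,\qquad m_-=(1-\eta)(\sqrt m-\sqrt d-r)^2,$$
and $N=2m_-/K$. There is an efficient reduction from $\cC_m(I+\Delta)$ to $\cW_N(f_w(\Delta))$ with error $\eps/4$, over all symmetric $\Delta$ with $\|\Delta\|\leq\eta$.
\end{prop}

\noindent\textbf{Proof}. {\it The map}. Form the matrices (\ref{bridge}). For $1\leq\ell<L$, call $\ell$ {\it good} if $V_\ell'V_\ell\succeq t_\ell m_-I$. For good $\ell$, the matrix $A_\ell=(V_\ell'V_\ell)^{-1}V_\ell'$ satisfies $A_\ell V_\ell=I$ and $\|A_\ell\|\leq\sigma_\ell:=(t_\ell m_-)^{-1/2}$. In this case put
\begin{equation}\label{Q}
Q_\ell=A_\ell(V_{\ell+1}-V_\ell)+\sqrt h\,(\sigma_\ell^2I-A_\ell A_\ell')^{1/2}\hat G_\ell .
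\end{equation}
Otherwise put $Q_\ell=0$. Let $a_\ell=h^{-1}\int_{t_{\ell-1}}^{t_\ell}w(t)\,dt$. By the Cauchy--Schwarz inequality,
$$v:=\sum_{\ell=1}^{L-1}ha_\ell^2\sigma_\ell^2\leq\frac1{m_-}\sum_{\ell=1}^{L-1}\frac1{t_\ell}\int_{t_{\ell-1}}^{t_\ell}w(t)^2dt\leq\frac K{m_-}.$$
Set $Q=\sum_{\ell<L}a_\ell Q_\ell+(K/m_--v)^{1/2}\hat G$. The output is $(Q+Q')/2$.

{\it An ideal path}. Let $\nu$ be the law of $(V_1,\dots,V_L)$. Let $\tilde\nu$ be the law of the Markov chain that starts from the same law of $V_1$ and follows (\ref{step}) with the factor $(I+hM_{t_\ell})^{1/2}$ deleted. The two transition laws have the same mean. By the chain rule and (\ref{klC}),
$$\KL(\nu\|\tilde\nu)=\sum_{\ell=1}^{L-1}\KL\big(\cC_m(I+hM_{t_\ell})\,\|\,\cC_m(I)\big)\leq L\cdot\frac{mdh^2}{2}\leq\frac{ndh}2 .$$
Hence $\TV(\nu,\tilde\nu)\leq\eps/32$ by (\ref{pinsker}) and (\ref{Lr}).

For the analysis only, modify the map by taking $Q_\ell=hM_{t_\ell}+\sqrt h\,\sigma_\ell\hat G_\ell$ whenever $\ell$ is not good. By Lemmas \ref{sv} and \ref{markov}, the original and modified maps agree under $\nu$ except with probability $Le^{-r^2/2}\leq\eps/8$.

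Apply the modified map to a path with law $\tilde\nu$. Condition on $V_1,\dots,V_\ell$ and $Q_1,\dots,Q_{\ell-1}$. If $\ell$ is good, the first term of (\ref{Q}) equals $hM_{t_\ell}+\sqrt hA_\ell G_\ell$. By Lemma \ref{tools}(a), $Q_\ell$ then has the law of $hM_{t_\ell}+\sqrt h\,\sigma_\ell G$. The same is true by definition if $\ell$ is not good. Therefore the $Q_\ell$'s are independent, and $Q$ has the law of $\bar M+\sqrt{K/m_-}\,G$, where $\bar M=\sum_{\ell<L}ha_\ell M_{t_\ell}$. So the output has exactly the law $\cW_N(\bar M)$.

{\it The mean}. Since $f_w(\Delta)=\int_0^1w(t)M_t\,dt$,
$$\|\bar M-f_w(\Delta)\|\leq h\int_0^1|w|+\int_{1-h}^1|w|\leq2\sqrt{hK}.$$
By (\ref{klW}) and (\ref{pinsker}), replacing $\bar M$ with $f_w(\Delta)$ costs at most $(NdhK/2)^{1/2}\leq\sqrt{ndh}\leq\eps/16$. The three errors add up to less than $\eps/4$. \done

Our second construction runs a linear recursion whose coefficient matrix is seen only through noise.

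\begin{prop}\label{backward}
Let $m\leq L$. For $0\leq\ell<m$, let $\alpha_\ell,\beta_\ell,\gamma_\ell$ be real and $\sigma_\ell>0$. For symmetric $M$, define $n\times d$ matrices by $U_0=0$ and
\begin{equation}\label{rec}
U_{\ell+1}=U_\ell(\alpha_\ell I+\beta_\ell M)+\gamma_\ell Z+\sigma_\ell G_\ell .
\end{equation}
Suppose that, for every $M$ in a class $\mathcal M$, the rows of $U_\ell$ have covariance matrix at most $s_\ell^2I$. Put $R=\sqrt n+\sqrt d+r$. If
$$N\geq2R^2\sum_{\ell<m}\beta_\ell^2s_\ell^2/\sigma_\ell^2,$$
there is an efficient reduction from $\cW_N(M)$ to the law of $U_m$ with error $\eps/8$, over all $M\in\mathcal M$.
\end{prop}

\noindent\textbf{Proof}. Let $N_\ell=2R^2\beta_\ell^2s_\ell^2/\sigma_\ell^2$. If $N_\ell=0$, step $\ell$ does not involve $M$ and is carried out directly. For the other steps, generate independent matrices $Y_\ell=M+\sqrt{2/N_\ell}\,\hat G_\ell$ by Lemma \ref{tools}(b). Draw $Z$. Having constructed $U_\ell$, stop with output $0$ if $\|U_\ell\|>Rs_\ell$. Otherwise $A_\ell=\beta_\ell\sqrt{2/N_\ell}\,U_\ell$ has norm at most $\sigma_\ell$, and we set
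$$U_{\ell+1}=U_\ell(\alpha_\ell I+\beta_\ell Y_\ell)+\gamma_\ell Z+(\sigma_\ell^2I-A_\ell A_\ell')^{1/2}\tilde G_\ell .$$
The new noise in this expression is $A_\ell\hat G_\ell+(\sigma_\ell^2I-A_\ell A_\ell')^{1/2}\tilde G_\ell$. By Lemma \ref{tools}(a), it is $\sigma_\ell$ times a standard matrix independent of $Z$ and the earlier steps.

Thus the algorithm can be coupled with (\ref{rec}) so that they agree until the first $\ell$ with $\|U_\ell\|>Rs_\ell$. In (\ref{rec}), the rows of $U_\ell$ are independent and identically distributed centered normal vectors. By Lemma \ref{sv}, such an $\ell$ exists with probability at most $Le^{-r^2/2}\leq\eps/8$. \done

\subsection{The Proof of Theorem \ref{T1}}\mbox{}

\noindent\textbf{Proof of (i)}. Apply Proposition \ref{forward} with $m=n$, $\eta=|\theta|$ and $w(t)=2t$. Then $K=2$, $N=m_-$ and $f_w(\theta P)=f_w(\theta)P$. Multiplying the output by $\sqrt N$, we obtain $\cW_1(\lambda_1P)$ with error $\eps/4$, where $\lambda_1=\sqrt Nf_w(\theta)$. Since $|f_w(\theta)|\geq|\theta|/(1+|\theta|)$,
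$$|\lambda_1|\geq\frac{\sqrt{1-|\theta|}}{1+|\theta|}\,(\sqrt n-\sqrt d-r)|\theta|\geq|\lambda|.$$
Lemma \ref{tools}(c) finishes the proof. \done

\noindent\textbf{Proof of (ii)}. The function $g(\mu)=\int_0^1e^{2\mu t}dt$ increases from $0$ to $\infty$ on $\R$. Define $\mu$ by $g(\mu)=1+\theta$. If $\theta>0$, then $0<\mu\leq\theta$, because $g(\mu)\geq1+\mu$. For $y>0$, the inequality $\tanh y\leq y$ is equivalent to $g(-y)\leq1/(1+y)$. So if $\theta<0$, then $0<-\mu\leq|\theta|/(1-|\theta|)\leq1$.

Take $M=\mu P$, $m=L$ and $(\alpha_\ell,\beta_\ell,\gamma_\ell,\sigma_\ell)=(1,h,0,\sqrt h)$ in (\ref{rec}). The rows of $U_\ell$ have covariance matrix $h\sum_{j<\ell}(I+hM)^{2j}$. This is at most $t_\ell I$ if $\mu<0$. If $\mu>0$, its norm is at most $\int_0^{t_\ell}e^{2\mu t}dt\leq t_\ell(1+\theta)$. We may therefore take $s_\ell^2=t_\ell(1+\theta_+)$, where $\theta_+=\max(\theta,0)$. As $h\sum_{\ell<L}t_\ell\leq1/2$, Proposition \ref{backward} applies with $N=(1+\theta_+)R^2$. For both signs of $\theta$,
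$$|\mu|\sqrt N\leq(1-|\theta|)^{-1}R|\theta|\leq|\lambda|.$$
Hence Lemma \ref{tools}(c), followed by division by $\sqrt N$, turns the input into $\cW_N(\mu P)$.

We have now produced $\cC_n(I+(g_L-1)P)$ with error $\eps/8$, where $g_L=h\sum_{j<L}(1+h\mu)^{2j}$. For $t\in[t_j,t_{j+1}]$, the numbers $2j\log(1+h\mu)$ and $2\mu t$ are at most $1$ and differ by at most $4h$. Thus $|g_L-(1+\theta)|\leq4eh\leq11h$. By (\ref{klC}) and $1+\theta\geq1/2$,
$$\KL\big(\cC_n(I+(g_L-1)P)\,\|\,\cC_n(I+\theta P)\big)\leq\frac{nd}2(22h)^2\leq\frac{\eps^2}{256}.$$
The conclusion follows from (\ref{pinsker}). \done

\section{Proof of Theorem \ref{T2}}\label{S3}

The constructions above return a nonlinear function of the unknown matrix, which is harmless for a multiple of a projection. For a general matrix we first use a pilot estimate to make the unknown part small, and then cancel the nonlinear terms to high order.

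\subsection{Auxiliary Results}
The first lemma is proved in the Appendix.

\begin{lem}\label{weight}
For each integer $J\geq1$ there is an explicit polynomial $w$ with $w(0)=0$ such that $\int_0^1wq=q(0)$ for all polynomials $q$ of degree at most $J$, and $\int_0^1w(t)^2t^{-1}dt\leq4(J+1)^4$.
\end{lem}

\begin{lem}\label{conj}
Let $B$ be a known positive definite matrix with $\|B\|\leq2$. From $M+B^{1/2}WB^{1/2}/\sqrt N$ one can generate $\cW_{N/4}(M)$ without knowing $M$.
\end{lem}

\noindent\textbf{Proof}. The law of $W$ is orthogonally invariant, so we may take $B={\rm diag}(b_1,\dots,b_d)$. The noise entries with $i\leq j$ are then independent, with variances $(1+\delta_{ij})b_ib_j/N$. Add independent symmetric noise with variances $(1+\delta_{ij})(4-b_ib_j)/N$. \done

\subsection{The Proof of Theorem \ref{T2}}
Set $\eta=8(\sqrt d+r)/\sqrt n$ and $J=\lceil40\Lambda\rceil$. Since $d\leq n$, we have $r^2\leq72\log(n/\eps)$, so $\eta^2$ is at most a universal multiple of $d_*/n$. Taking $C$ large, we get $2\eta\leq(d_*/n)^{1/4}\leq1/2$. Also $1\leq\Lambda\leq\log(n/\eps)$. It follows that
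\begin{equation}\label{J}
(2\eta)^J\leq(\eps/n)^{10},\qquad J\leq41\Lambda,\qquad J+1\leq L.
\end{equation}

\noindent\textbf{Proof of (i)}. Split the sample into $X_1$ and $X_2$, with $n_1=\lfloor n/2\rfloor$ and $m=n-n_1$ rows. Put
$$S=X_1'X_1/n_1,\qquad\Delta=S^{-1/2}\Sigma S^{-1/2}-I.$$
Write $X_1=G\Sigma^{1/2}$. Then $I+\Delta$ has the same eigenvalues as $(G'G/n_1)^{-1}$. By Lemma \ref{sv} and $\Sigma\preceq I$, we have $\|\Delta\|\leq\eta$ and $\|S\|\leq2$ outside an event of probability $2e^{-r^2/2}\leq\eps/8$. Condition on such a value of $S$. (If $\|S\|>2$, the algorithm returns $0$.)

Now $X_2S^{-1/2}\sim\cC_m(I+\Delta)$. Apply Proposition \ref{forward} with the polynomial $w$ of Lemma \ref{weight}. This gives $\cW_{N_1}(f_w(\Delta))$ with error $\eps/4$, where $N_1=2m_-/K\geq c_1n/\Lambda^4$ for a universal $c_1>0$. For $|x|\leq\eta$ and $t\in[0,1]$, write
$$\frac x{1+tx}=x\sum_{j=0}^J(-tx)^j+\frac{x(-tx)^{J+1}}{1+tx}.$$
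The first term integrates against $w$ to $x$, and the second is at most $\eta^J$ in absolute value. Hence $\|f_w(\Delta)-\Delta\|\leq\sqrt K\eta^J$. By (\ref{klW}), (\ref{pinsker}) and (\ref{J}), replacing $f_w(\Delta)$ with $\Delta$ costs at most $\sqrt{nd}\,\eta^J\leq\eps/4$.

Finally, if $Y\sim\cW_{N_1}(\Delta)$, then $S^{1/2}(I+Y)S^{1/2}$ has the law of $\Sigma+S^{1/2}WS^{1/2}/\sqrt{N_1}$. Lemma \ref{conj} turns this into $\cW_{N_1/4}(\Sigma)$, a law that does not depend on $S$. Adding noise lowers $N_1/4$ to $cn/\Lambda^4$ with $c=c_1/4$. The total error is less than $\eps$. \done

\noindent\textbf{Proof of (ii)}. By Lemma \ref{tools}(b) and symmetrization, we obtain independent $S$ and $Y$ with law $\cW_{N/2}(\Sigma)$. Since $N\geq n$, with probability at least $1-e^{-r^2/2}$,
$$\|S-\Sigma\|\leq2(2\sqrt d+r)/\sqrt N\leq\eta/2.$$
Condition on such a value of $S$. Then $S\succeq I/2$, and $\Delta=S^{-1/2}\Sigma S^{-1/2}-I$ satisfies $\|\Delta\|\leq\eta$. (If $S\succeq I/2$ fails, the algorithm returns $0$.) Lemma \ref{conj} with $B=S^{-1}$ turns $S^{-1/2}YS^{-1/2}-I$ into $\cW_{N/8}(\Delta)$. It suffices to produce $\cC_n(I+\Delta)$ from this observation, since right multiplication by $S^{1/2}$ then gives $\cC_n(\Sigma)$.

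Let $\sigma^2=1/(4(J+1))$, and define
$$\psi(z)=\sigma^2\sum_{j=0}^Jz^{2j},\qquad\varphi(z)=\Big(1+\frac z2-\psi(z)\Big)^{1/2}=\sum_{j\geq0}c_jz^j .$$
On the closed unit disk $|z/2-\psi(z)|\leq3/4$. So $\varphi$ is analytic there, with $|\varphi|\leq2$, and the $c_j$'s are real with $|c_j|\leq2$. Put $A=2\Delta$, so that $\|A\|\leq2\eta\leq1/2$. Consider the following case of (\ref{rec}), with $M=\Delta$ and $\beta_\ell=2$:
$$U_{\ell+1}=U_\ell A+c_{J-\ell}Z+\sigma G_\ell,\qquad0\leq\ell\leq J.$$
The rows of each $U_\ell$ have covariance matrix of norm at most
$$\Big(\sum_{j\geq0}2\cdot2^{-j}\Big)^2+\sigma^2\sum_{j\geq0}4^{-j}\leq17.$$
Thus Proposition \ref{backward} applies if $N/8\geq544R^2(J+1)^2$. This holds for large $C$, because $R\leq2\sqrt n$ and $J\leq41\Lambda$.

Let $\varphi_J(z)=\sum_{j\leq J}c_jz^j$. Solving the recursion gives
$$U_{J+1}=Z\varphi_J(A)+\sigma\sum_{j=0}^JG_{J-j}A^j\sim\cC_n\big(\varphi_J(A)^2+\psi(A)\big).$$
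By construction, $\varphi(A)^2+\psi(A)=I+\Delta$. Moreover $\|\varphi_J(A)-\varphi(A)\|\leq2(2\eta)^J$, so $\|\varphi_J(A)^2-\varphi(A)^2\|\leq12(2\eta)^J$. By (\ref{klC}), (\ref{pinsker}) and (\ref{J}), the law of $U_{J+1}$ is within $12\sqrt{nd}\,(\eps/n)^{10}\leq\eps/4$ of $\cC_n(I+\Delta)$. The total error is at most $e^{-r^2/2}+\eps/8+\eps/4<\eps$. \done

\section{Proof of Theorem \ref{T3}}\label{S4}

\subsection{Auxiliary Results}
We first show how to trade signal strength for additional samples.

\begin{lem}\label{dilute}
Let $\theta>0$, $m\geq n$ and $\theta_1=\theta n/m$. There is a reduction from $\cC_n(I+\theta uu')$ to $\cC_m(I+\theta_1uu')$ with error $\sqrt{2\theta}$, over all unit vectors $u$ and $u=0$. Its running time is polynomial in $m$ and $d$.
\end{lem}

\noindent\textbf{Proof}. The input has the law of $G+\sqrt\theta\,\xi u'$ with $\xi\sim N(0,I_n)$. Append $m-n$ standard rows, and multiply on the left by an independent $m\times m$ Haar orthogonal matrix. The result has the law of $\tilde G+\sqrt\theta\,|\xi|\,\omega u'$, where $\omega$ is uniform on the unit sphere of $\R^m$ and $\tilde G,\xi,\omega$ are independent. The target has the same form with $\sqrt{\theta_1}\,|\xi_1|$ in place of $\sqrt\theta\,|\xi|$, where $\xi_1\sim N(0,I_m)$.

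Conditioning on $\xi,\xi_1,\omega$ and using (\ref{pinsker}), we bound the error by $\frac12\E\big|\sqrt\theta|\xi|-\sqrt{\theta_1}|\xi_1|\big|$. Now $\theta n=\theta_1m$, and
$$\E\big||\xi|-\sqrt n\big|\leq\big[\E(|\xi|^2-n)^2/n\big]^{1/2}=\sqrt2.$$
The same bound holds for $\xi_1$ and $m$. The lemma follows. \done

Under the uniform prior on $u$, the posterior laws in both models have the form below. The proof of the next lemma is in the Appendix.

\begin{lem}\label{bingham}
Let $d\geq4$, and let $A$ be symmetric with $\|A\|\leq d/16$. Let $u$ have density proportional to $\exp(u'Au)$ on the unit sphere of $\R^d$, and put $H=\E uu'$.

(a) $H\preceq(d-4\|A\|)^{-1}I$.

(b) If $A\succeq0$, then $|\E u'Bu-d^{-1}\tr B|\leq8\|B\|d^{-2}\tr A$ for every symmetric $B$.

(c) ${\rm Var}(u'Bu)\leq16d^{-1}\,\E|Bu|^2$ for every symmetric $B$.
\end{lem}

\subsection{The Proof of Theorem \ref{T3}}\mbox{}

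{\it Existence}. Take $\eps=1/(n+d)$. For (i), let $m=\max(n,4d)$, and apply Lemma \ref{dilute} followed by Theorem \ref{T1}(i). Here $r=o(\sqrt m)$ and $\sqrt m-\sqrt d\geq\sqrt m/2$. So, for large $n$, we reach every
$$\lambda\leq\frac{\theta_1\sqrt m}4=\frac{\theta n}{4\sqrt m}.$$
This suffices because $m\leq4(n+d)$. The existence statements in (ii) and (iii) follow directly from Theorem \ref{T1}.

\medskip
{\it A two-point bound}. The Hellinger affinity $\rho(\mu,\nu)=\int\sqrt{d\mu\,d\nu}$ does not decrease when a randomized map is applied to both laws. It changes by at most $\sqrt{2\eps}$ when one law is moved by $\eps$ in total variation. Choose unit vectors $u_1,u_2$ at an angle $\alpha$ with $\sin^2\alpha=1/(n\theta^2)$. The usual formulas for normal laws give
\begin{align*}
\rho\big(\cC_n(I+\theta u_1u_1'),\cC_n(I+\theta u_2u_2')\big)&=\Big(1+\frac{\theta^2\sin^2\alpha}{4(1+\theta)}\Big)^{-n/2}\to e^{-1/8},\\
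\rho\big(\cW_1(\lambda u_1u_1'),\cW_1(\lambda u_2u_2')\big)&=\exp\Big(-\frac{\lambda^2}{8n\theta^2}\Big).
\end{align*}
Therefore ${\rm Cov}\to{\rm Wig}$ implies $\lambda\leq(1+o(1))\theta\sqrt n$, and ${\rm Wig}\to{\rm Cov}$ implies $\lambda\geq(1-o(1))\theta\sqrt n$. This completes (iii), and proves the converse statements in (i) and (ii) along the indices with $d\leq n$.

By passing to a subsequence, we assume from now on that $d\geq n$. Let $u$ be uniform on the sphere. The joint law of $u$ and the output of the reduction is within $o(1)$ of the joint law of $u$ and the target observation. Also, given the input, the output is independent of $u$.

\medskip
{\it The converse in (i)}. Let $X$ be the input and $Y$ the output. Given $(X,Y)$, the vector $u$ has the law in Lemma \ref{bingham} with $A=\theta X'X/(2+2\theta)$. By Lemma \ref{sv} and the law of large numbers, with probability tending to one,
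$$\|A\|\leq5\theta d\leq d/16,\qquad\tr A\leq\theta nd,\qquad\|Y\|\leq\lambda+3\sqrt d,\qquad|\tr Y|\leq\lambda+d.$$
On this event apply Lemma \ref{bingham}(b), (c) with $B=Y$. By the Chebyshev inequality, with conditional probability at least $3/4$,
$$u'Yu\leq1+\frac\lambda d+(\lambda+3\sqrt d)\Big(\frac{8\theta n}d+\frac8{\sqrt d}\Big).$$
In the target model $u'Yu\sim N(\lambda,2)$. So $u'Yu\geq\lambda-3$ with probability at least $0.9$ for large $n$. The two events must intersect. Since $\theta n/d\to0$ and $d\to\infty$, we get $\lambda=O(1+\theta n/\sqrt d)$. As $\lambda\to\infty$, this gives $\lambda=O(\theta n/\sqrt d)$.

\medskip
{\it The converse in (ii)}. Suppose that $\lambda\leq\theta\sqrt d/32$ along a subsequence. Let $Y$ be the input and $X$ the output. Given $(X,Y)$, the vector $u$ has the law in Lemma \ref{bingham} with $A=\lambda Y/2$. With probability tending to one,
$$\|A\|\leq\frac{\lambda(\lambda+3\sqrt d)}2\leq\frac{\theta d}{16},\qquad\|X\|\leq3\sqrt d,\qquad\|X\|_\HS^2\leq nd\Big(1+\frac\theta8\Big),$$
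where the last bound uses $\theta\sqrt n\to\infty$. On this event and for large $n$, Lemma \ref{bingham}(a) gives
$$\E\big(|Xu|^2\,\big|\,X,Y\big)\leq n\,\frac{1+\theta/8}{1-\theta/4}\leq n\Big(1+\frac\theta2\Big).$$
Part (c) with $B=X'X$ then gives
$${\rm Var}\big(|Xu|^2\,\big|\,X,Y\big)\leq16d^{-1}\|X\|^2\cdot2n\leq288n.$$
Since $\sqrt n=o(\theta n)$, we conclude that $|Xu|^2\leq n(1+3\theta/4)$ with probability tending to one. In the target model $|Xu|^2$ has the law of $(1+\theta)\chi^2(n)$, for which this event has probability tending to zero. This is a contradiction, so $\lambda>\theta\sqrt d/32$ for all large $n$. \done

\section{Appendix}\label{S5}

Here we prove Lemmas \ref{markov}, \ref{weight} and \ref{bingham}.

\medskip
\noindent\textbf{Proof of Lemma \ref{markov}}. The rows of (\ref{bridge}) are independent centered Gaussian processes. In an eigenbasis of $\Delta$, their coordinates are also independent. Consider one coordinate, with eigenvalue $x$, and denote its value at time $t=t_\ell$ by $v_t$. For $s\leq t$,
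$$\E v_sv_t=st(1+x)+s(1-t)=s(1+tx).$$
This proves the first claim. Put $b=x/(1+tx)$ and $e=v_{t+h}-(1+hb)v_t$. Since $(1+hb)(1+tx)=1+(t+h)x$, we have $\E v_se=0$ for all $s\leq t$. Hence $e$ is independent of the past, and
$$\E e^2=\E ev_{t+h}=\big(1+(t+h)x\big)\big[t+h-t(1+hb)\big]=h\,\frac{1+(t+h)x}{1+tx}=h(1+hb).$$
This is (\ref{step}). \done

\noindent\textbf{Proof of Lemma \ref{weight}}. Let $p_j$ be the Legendre polynomials on $[0,1]$, normalized by $p_j(0)=1$. Then $|p_j|\leq1$ on $[0,1]$ and $\int_0^1p_ip_j=\delta_{ij}/(2j+1)$. Define
$$w=\sum_{j=0}^J(2j+1)p_j-(J+1)^2p_{J+1}.$$
Clearly $w(0)=0$, and $\int_0^1wp_j=1=p_j(0)$ for $j\leq J$. This gives the reproducing property. Applying it to $q(t)=w(t)/t$, which has degree $J$, we find that $\int_0^1w(t)^2t^{-1}dt$ equals the derivative of $w$ at $0$. Now $w$ has degree $J+1$, and $|w|\leq2(J+1)^2$ on $[0,1]$. By the Markov inequality for polynomials, its derivative is bounded on $[0,1]$ by $2(J+1)^2\cdot2(J+1)^2$. \done

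\noindent\textbf{Proof of Lemma \ref{bingham}}. We may assume $A={\rm diag}(a_1,\dots,a_d)$. By sign symmetry $H$ is diagonal, with entries $m_i=\E u_i^2$. Put $F(u)=u'Au$. The spherical Laplacian of $u_i^2$ is $2-2du_i^2$. The inner product of the spherical gradients of $u_i^2$ and $F$ is $4u_i^2(a_i-F)$. By integration by parts, the sum of these two functions has mean zero, that is,
\begin{equation}\label{ibp}
dm_i-1=2\,\E\big[u_i^2(a_i-F)\big].
\end{equation}
The right side is at most $4\|A\|m_i$, which proves (a). In particular $H\preceq2I/d$. If $A\succeq0$, then (\ref{ibp}) gives
$$\sum_{i=1}^d|dm_i-1|\leq2\sum_{i=1}^da_im_i+2\,\E F=4\tr(AH)\leq\frac{8\tr A}d,$$
and (b) follows.

The sphere has Ricci curvature $d-2$. The Hessian of $F$ in a unit tangent direction $v$ is $2v'Av-2F$, which is at most $4\|A\|$. The Bakry--\'Emery curvature is therefore at least $d-2-d/4\geq d/4$. By \cite[Proposition 4.8.1]{BGL}, ${\rm Var}(f)\leq(4/d)\,\E|\nabla f|^2$ for every smooth $f$. Taking $f(u)=u'Bu$, for which $|\nabla f|\leq2|Bu|$, we obtain (c). \done

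\end{document}
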